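\documentclass[12pt,reqno]{amsart}
\usepackage[a4paper,margin=1.25in]{geometry}
\usepackage{amssymb,amsmath,amsthm,enumitem}
\usepackage[linktocpage=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[theorem]{Definition}
\newtheorem{note}[theorem]{Note}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\roman*)}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bF}{\mathbf F}
\newcommand{\bG}{\mathbf G}
\newcommand{\calB}{\mathcal B}
\newcommand{\calG}{\mathcal G}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calX}{\mathcal X}
\newcommand{\lmax}{\lambda_{\max}}
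\DeclareMathOperator{\vol}{vol}

\title{Weak approximation and thin sets for random Campana orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study Campana points on orbifolds $(\PP^n,D)$ over $\Q$ whose boundary has random coefficients. For all degrees and finite weights with $\deg D<n-1$, we prove that $100\%$ of these orbifolds satisfy the Campana Hasse principle and weak approximation to any fixed level. When they are locally soluble, their Campana points almost always escape any given thin subset of the universal family. For many types of boundary we reach the log Fano bound $\deg D<n+1$. For hyperplane arrangements our range goes beyond the square-root barrier, and we deduce the Hasse principle for almost all systems of $c$ diagonal equations of degree $m$ in more than $(c+2)m$ variables.
\end{abstract}

\maketitle
\tableofcontents

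\section{Introduction}

Let $F_1,\dots,F_r$ be integral forms in $n+1$ variables and let $m_1,\dots,m_r\geq2$ be integers. The most concrete problem in the theory of Campana points is to find primitive vectors $x$ for which each $F_i(x)$ is \emph{$m_i$-full}, meaning that every prime dividing it does so at least $m_i$ times. The relevant geometric object is the orbifold $(\PP^n,D)$ with
$$
D=\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr)\{F_i=0\},
$$
and solutions are expected to be plentiful when it is log Fano, that is, when $\deg D<n+1$. The conjecture of Pieropan, Smeets, Tanimoto and V\'arilly-Alvarado \cite[Conj.~1.1]{PSTVA} predicts their number after a thin set has been removed, which raises the question of whether anything is left \cite[Question~3.8]{PSTVA}. Nakahara and Streeter posed this question for hyperplane boundaries \cite[Question~1.2]{NS}. They showed that the answer is positive whenever Campana points exist and satisfy weak weak approximation \cite[Thm.~1.1]{NS}.

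Approximation is known only for special boundaries. Nakahara and Streeter proved it for at most $n+1$ hyperplanes, and for $n+2$ hyperplanes of common weight $m$ if $m=2$ or if $n$ is at least about $m^2$ \cite[Thm.~1.3, Cor.~1.4]{NS}. The case of one quadric is treated in \cite{MNS}. Wei \cite{WEI} has settled log Fano orbifold lines, as well as $n+3$ hyperplanes or two quadrics of weight $2$. Counting results for $n+2$ hyperplanes appear in \cite{BY,BBK}. Going further leads to hard problems about rational points. A component of high degree leads to a Fano cyclic cover of $\PP^n$, while $n+1+c$ hyperplanes lead to $c$ diagonal equations. In the latter case the log Fano condition is $\sum 1/m_i>c$, but the usual circle method needs $\sum1/m_i>2c$ even if one grants square-root cancellation on the minor arcs.

For rational points, such gaps have been closed on average. Poonen and Voloch \cite{PV} conjectured that almost all Fano hypersurfaces satisfy the Hasse principle. This was proved by Browning, Le Boudec and Sawin \cite{BLS}, and for cubic surfaces by Browning and Zanoli \cite{BZ}. Earlier, Br\"udern and Dietmann \cite{BD} had treated almost all diagonal forms of degree $m$ in at least $3m+2$ variables. In this paper we prove theorems of this kind for Campana points. We allow any number of boundary components, of any degrees and any finite weights, and we obtain approximation as well as existence.

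\subsection{Results}

Fix $n\geq2$. A \emph{numerical type} is a list $\tau=(d_1,m_1;\dots;d_r,m_r)$ of degrees $d_i\geq1$ and weights $m_i\geq2$. We put $\deg\tau=\sum d_i(1-1/m_i)$ and call $\tau$ log Fano if $\deg\tau<n+1$. We order the orbifolds of type $\tau$ by the size of the coefficients of the $F_i$ (Definition~\ref{def:family}). \emph{Campana weak approximation to level $Q$} (Definition~\ref{def:level}) asks that every adelic Campana point be approximated by a global one, modulo $Q$ and to within $1/Q$ at the real place.

\begin{theorem}\label{thm:main}
Let $\tau$ be a log Fano numerical type satisfying one of the following conditions.
\begin{enumerate}
\item $\deg\tau<n-1$.
\item $\deg\tau<n$ and $d_i\geq2$ for all $i$.
\item All weights equal $m$, all degrees are at least $4$, and $n\geq4m-2$.
\item $r=1$. Here we exclude the types $(n+1,m)$ with $m>n(n+1)/2$ and, if $n\leq12$, the types $(n+2,n+1)$ and $(n+3,n/2+1)$.
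\end{enumerate}
Then, for every $Q\geq1$, almost all orbifolds of type $\tau$ satisfy Campana weak approximation to level $Q$. In particular, almost all of them satisfy the Campana Hasse principle, and a positive proportion have a Campana point.
\end{theorem}

Theorem~\ref{thm:general} below is more precise. It also gives a lower bound for the number of approximating points, with the exponent predicted in \cite{PSTVA}.

Our second result is an average form of the Hilbert property. Let $V$ be the affine space of tuples $\bF=(F_1,\dots,F_r)$ of degrees $d_1,\dots,d_r$.

\begin{theorem}\label{thm:thin}
Let $\tau$ be as in Theorem~\ref{thm:main}. Fix a thin set $Z\subset(V\times\PP^n)(\Q)$ and an integer $e\geq1$. For almost all orbifolds of type $\tau$ with an adelic Campana point, the following hold.
\begin{enumerate}
\item There is a Campana point $P$ with $(\bF,P)\notin Z$.
\item No hypersurface of degree at most $e$ contains all the Campana points.
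\end{enumerate}
\end{theorem}

The set $Z$ may come from covers such as $u^{m_i}=aF_i(x)$, which vary with the orbifold. For hyperplanes, condition (i) of Theorem~\ref{thm:main} reads as follows.

\begin{corollary}\label{cor:hyperplanes}
Theorems~\ref{thm:main} and~\ref{thm:thin} hold for arrangements of $n+1+c$ hyperplanes in $\PP^n$ whose weights satisfy $\sum1/m_i>c+2$.
\end{corollary}

This range passes the square-root barrier once $c\geq3$, and it is asymptotic to the log Fano range as $c\to\infty$. For weight $2$ it allows $2n-3$ hyperplanes, against the log Fano bound of $2n+1$.

The proof also applies to rational points. Given $r=n+1+c$ linear forms $\bF$ in general position, let $Y_\bF\subset\PP^{r-1}$ be defined by the condition that $(u_1^m,\dots,u_r^m)$ lie in the image of $\bF$. It is a smooth complete intersection of $c$ diagonal hypersurfaces of degree $m$, and it is Fano when $r>cm$.

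\begin{theorem}\label{thm:diagonal}
Let $c\geq1$, $m\geq2$ and $r>(c+2)m$. Then $Y_\bF$ satisfies the Hasse principle for almost all integral $\bF$.
\end{theorem}

For $c=1$ this is comparable with \cite{BD}, although the equations are ordered differently.

\begin{note}
These results do not answer the question of Nakahara and Streeter for any individual orbifold, since the exceptional set depends on $Q$. They also leave open the range $n-1\leq\deg D<n+1$ for hyperplanes.
\end{note}

As in \cite{BD,BLS}, we estimate the second moment of a counting function by the geometry of numbers. The restriction to good vectors, and the use of products of linear forms in Lemma~\ref{lem:pair}, follow Zanoli \cite{ZAN} and Browning and Zanoli \cite{BZ}. Two further difficulties arise here, because the correlation between two points is a product of $r$ factors and $r$ may exceed $n$. First, we must bound each factor by the $(1-1/m_i)$-th power of its trivial estimate. Second, the values of a random linear form at two points may be confined to a sparse progression of high rank. We overcome the second difficulty by taking $F_i(x)$ to be a power of a product of many primes, for which Lemma~\ref{lem:tree} gives a nearly optimal bound. Variables of this shape have long been used in Waring's problem; see \cite{VAU} and the recent work \cite{CD}.

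\subsection{Conventions}

\subsubsection*{Number theory}
We work over $\Q$ and fix a finite set of places $S$ containing $\infty$. We write $v_p$ for the $p$-adic valuation and $\omega(g)$ for the number of primes dividing $g$. A vector or form is \emph{primitive} if its entries or coefficients are coprime. The height of a point of $\PP^n(\Q)$ is the supremum norm of a primitive representative. All $o(1)$ terms refer to the limit $A\to\infty$.

\subsubsection*{Geometry}
Thin sets are those of \cite[\S3.1]{SER}. We identify forms with their coefficient vectors and write $|\cdot|$ for the Euclidean norm. The successive minima of a lattice $\Lambda$ are $\lambda_1(\Lambda)\leq\lambda_2(\Lambda)\leq\cdots$, and the last of them is $\lmax(\Lambda)$. A sublattice $\Lambda\subset\Z^s$ is \emph{primitive} if $\Z^s/\Lambda$ is torsion-free.

\section{Orbifolds in families}

In this section we define our families and isolate the numerical condition used in the proofs.

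\subsection{Campana points}
Let $V$ be as above and put $M=\dim V$.

\begin{mydef}\label{def:family}
A property holds for \emph{almost all} $\bF\in V(\Z)$ if it fails for $o(A^M)$ tuples with coefficients in $[-A,A]$. An \emph{orbifold of type $\tau$} is given by a tuple $\bF$ of primitive forms defining smooth hypersurfaces that meet transversally. We equip it with the model $\PP^n_\Z$.
\end{mydef}

A positive proportion of tuples define orbifolds. Since $n\geq2$, the boundary components are geometrically irreducible, so the following agrees with \cite[Def.~2.4]{NS}.

\begin{mydef}
Let $p\notin S$. A point of $\PP^n(\Q_p)$, with primitive representative $x$, is a \emph{local Campana point} if for each $i$ either $v_p(F_i(x))=0$ or $v_p(F_i(x))\geq m_i$. At a place of $S$ every point is a local Campana point. An \emph{adelic Campana point} is a choice of a local Campana point at every place. A \emph{Campana point} is a point of $\PP^n(\Q)$ that is a local Campana point at every place.
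\end{mydef}

\begin{mydef}\label{def:level}
A point $P\in\PP^n(\Q)$ \emph{approximates $(P_v)$ to level $Q$} if $P\equiv P_p\bmod p^{v_p(Q)}$ for all $p\mid Q$ and the angle between $P$ and $P_\infty$ is less than $1/Q$. An orbifold satisfies \emph{Campana weak approximation to level $Q$} if every adelic Campana point is approximated to level $Q$ by a Campana point outside the boundary.
\end{mydef}

If this holds for all $Q$, then the orbifold satisfies Campana weak approximation in the sense of \cite[Def.~2.7]{NS}.

\subsection{Admissible types}
Put
$$
\sigma=\sum_{i=1}^r\Bigl(1-\frac1{m_i}\Bigr),\qquad \iota=n+1-\deg\tau,\qquad N=\binom{n+2}2,
$$
and
$$
\gamma=\begin{cases}(n-1)/2&\text{if }\min d_i=1,\\ n/2&\text{if }\min d_i\in\{2,3\},\\ \max\{n/2,N/8\}&\text{if }\min d_i\geq4.\end{cases}
$$

\begin{mydef}
The type $\tau$ is \emph{admissible} if $\sigma<n-1$ and $\sigma<\gamma\iota$.
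\end{mydef}

\begin{lemma}\label{lem:ranges}
Every type in Theorem~\ref{thm:main} is admissible.
\end{lemma}

\begin{proof}
In case (i) we have $\iota>2$ and $\sigma\leq\deg\tau<n-1\leq2\gamma$. In case (ii) we have $\iota>1$ and $\sigma<n/2\leq\min\{\gamma,n-1\}$. In case (iii) we have $\iota\geq1/m$ and $\sigma<(n+1)/4<n-1$, so $\sigma/\iota<m(n+1)/4\leq N/8$.

In case (iv) write $\tau=(d,m)$, so that $\sigma<1\leq n-1$. The number $I=m\iota$ is a positive integer, and $\sigma/\iota=(m-1)/I$. If $d=1$, this ratio is less than $1/n\leq\gamma$. If $2\leq d\leq n$, then $I\geq m+n$ and the ratio is less than $1\leq\gamma$. If $d=n+1$, it equals $(m-1)/(n+1)$, which is less than $n/2$ for $m\leq n(n+1)/2$. If $d=n+1+j$ with $j\geq1$, it equals $(n+1-I)/(jI)$. This is less than $n/2$ unless $I=1$ and $j\leq2$, which gives the types $(n+2,n+1)$ and $(n+3,n/2+1)$. For these the ratio is at most $n$, and $n<N/8$ when $n\geq13$.
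\end{proof}

From now on $\tau$ is admissible. We fix $\kappa$ with $\sigma/\iota<\kappa<\gamma$ and put $X=A^\kappa$, so that $X^\iota A^{-\sigma}$ is a positive power of $A$. We also fix $\eta>0$, sufficiently small in terms of $n$, $\tau$ and $\kappa$.

\section{Lattices}

In this section we study the lattices of forms vanishing at one or two points of height about $X$.

\subsection{Background}
We use the following standard facts about a lattice $\Lambda$ of rank $e$, with dual $\Lambda^*$ and minima $\lambda_1,\dots,\lambda_e$ (see \cite[Ch.~VIII]{CAS} and \cite{SCH}). The implied constants depend only on the ambient dimension.
\begin{enumerate}[label=(L\arabic*)]
\item\label{L1} We have $\det\Lambda\asymp\lambda_1\cdots\lambda_e$ and $\lambda_e\cdot\lambda_1(\Lambda^*)\asymp1$. The number of lattice vectors of length at most $t$ is $\asymp\prod_j(1+t/\lambda_j)$.
\item\label{L2} If $\Lambda\subset\Z^s$ is primitive, then $\det(\Lambda^\perp\cap\Z^s)=\det\Lambda$, and $\Lambda^*$ is the orthogonal projection of $\Z^s$ to the span of $\Lambda$.
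\item\label{L3} Let $t\geq\lambda_e$, and let $C$ be a convex set of diameter at most $t$ in the affine span of a coset of $\Lambda$. Then $C$ contains $(\vol C+O(\lambda_et^{e-1}))/\det\Lambda$ points of that coset.
\item\label{L4} There are $O(\Delta^s)$ primitive sublattices of $\Z^s$ of given rank and determinant at most $\Delta$.
\end{enumerate}

\subsection{Good vectors}
Let $\Lambda_d(x)$ be the lattice of integral forms of degree $d$ vanishing at $x$. For primitive $x$ it has determinant $|\nu_d(x)|\asymp|x|^d$, where $\nu_d(x)$ is the vector of monomials of degree $d$.

\begin{mydef}
A primitive vector $x\in\Z^{n+1}$ with $|x|\asymp X$ is \emph{good} if
$$
\lmax(\Lambda_1(x))\leq X^{1/n+\eta}\quad\text{and}\quad\lmax(\Lambda_2(x))\leq X^{4/N+\eta}.
$$
\end{mydef}

\begin{lemma}\label{lem:good}
All but $o(X^{n+1})$ primitive vectors with $|x|\asymp X$ are good.
\end{lemma}

\begin{proof}
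Let $\varepsilon>0$ be small in terms of $\eta$. A primitive linear form $\ell$ with $|\ell|\leq X$ has $O(X^n/|\ell|)$ zeros with $|x|\ll X$. Summing over $\ell$, we find that $\lambda_1(\Lambda_1(x))\geq X^{1/n-\varepsilon}$ for all but $o(X^{n+1})$ vectors. For these, \ref{L1} gives $\lmax(\Lambda_1(x))\ll X^{1/n+n\varepsilon}$.

A quadratic form that is irreducible over $\Q$ has $O(X^{n-1+\varepsilon})$ primitive zeros with $|x|\ll X$, uniformly in its coefficients. For rank at least $3$ this is \cite[Thm.~2]{HB}, and for rank $2$ the rational zeros lie in a subspace of codimension $2$. So the irreducible forms of norm at most $X^{2/N-2\varepsilon}$ have $o(X^{n+1})$ such zeros in total. Since $2/N\leq1/n$, the zeros of reducible forms of this size were discarded in the first step. Thus $\lambda_1(\Lambda_2(x))\geq X^{2/N-2\varepsilon}$ for almost all $x$. As $\Lambda_2(x)$ has rank $N-1$, \ref{L1} gives $\lmax(\Lambda_2(x))\ll X^{4/N+2N\varepsilon}$.
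\end{proof}

\subsection{Pairs of vectors}
Let $x,x'$ be linearly independent good vectors, and let $g$ be the greatest common divisor of their $2\times2$ minors. Then $x'\equiv sx\bmod g$ for some unit $s$ modulo $g$. Put
$$
\theta=|x\wedge x'|/X^2,\qquad H=g/\theta,\qquad \Lambda_d(x,x')=\Lambda_d(x)\cap\Lambda_d(x').
$$
We have $\theta\ll1$ and $\det\Lambda_1(x,x')=X^2/H$. In particular, $g\ll H\leq X^2$.

\begin{lemma}\label{lem:pair}
Let $d$ be one of the $d_i$.
\begin{enumerate}
\item The image of $F\mapsto(F(x),F(x'))$ on integral forms of degree $d$ is
$$\Gamma_d=\{(y,y')\in\Z^2:y'\equiv s^dy\bmod g\}.$$
\item We have $g\det\Lambda_d(x,x')=|\nu_d(x)\wedge\nu_d(x')|\asymp X^{2d}\theta$.
\item We have $\lmax(\Lambda_d(x))\ll A^{1-\eta}$. If $d\geq2$, then $\lmax(\Lambda_d(x,x'))\ll A^{1-\eta}$.
\item We have $H\ll AX^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
After a unimodular change of variables we have $x=(1,0,\dots,0)$ and $x'=(s,g,0,\dots,0)$ with $\gcd(s,g)=1$. Evaluating monomials gives (i). Hence $\nu_d(x)$ and $\nu_d(x')$ span a lattice of index $g$ in its saturation, which gives the equality in (ii) by \ref{L2}. The order of magnitude follows because $\nu_d$ embeds the compact manifold $\PP^n(\R)$ in a projective space.

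In the same coordinates, the forms vanishing at $x$ and $x'$ are spanned by the monomials other than $z_0^d$ and $z_1^d$. If $d\geq2$, they are therefore spanned over $\Q$ by the products $\ell\ell'\mu$ with $\ell\in\Lambda_1(x)$, $\ell'\in\Lambda_1(x')$ and $\mu$ a monomial in the original coordinates. Choosing $\ell$ and $\ell'$ from short bases gives $\lmax(\Lambda_d(x,x'))\ll X^{2/n+2\eta}$. If $d\geq4$, we may use $\Lambda_2$ in place of $\Lambda_1$ and obtain the bound $X^{8/N+2\eta}$. By the definition of $\gamma$, one of these bounds is available and is at most $X^{1/\gamma+2\eta}\leq A^{1-\eta}$. For $\Lambda_d(x)$ the same argument applies with a single factor, for every $d\geq1$. This proves (iii).

Part (iv) is clear for $d\geq2$. For $d=1$, note that $\Lambda_1(x,x')$ has corank one in $\Lambda_1(x)$. Its determinant is thus $\gg X/\lmax(\Lambda_1(x))\gg X/A$, and so $H\ll AX$.
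\end{proof}

For $d=1$ the second bound in (iii) can fail. Put $A_0=A^{1-\eta}$.

\begin{mydef}
The pair $(x,x')$ is \emph{exceptional} if some $d_i$ equals $1$ and $\lmax(\Lambda_1(x,x'))>A_0$. In that case let $j\geq1$ be the number of minima of $\Lambda_1(x,x')$ exceeding $A_0$. Let $\Lambda'$ be the saturation of the sublattice generated by its vectors of length at most $A_0$, and put
$$
K=\frac{X^2}{A_0^j\det\Lambda'}.
$$
\end{mydef}

The determinant of $\Lambda'$ is comparable to the product of the first $n-1-j$ minima of $\Lambda_1(x,x')$. By \ref{L1}, an exceptional pair therefore satisfies
\begin{equation}\label{eq:K}
H\ll K,\qquad \#\{\ell\in\Lambda_1(x,x'):|\ell|\ll A\}\ll A^{n-1}K/X^2.
\end{equation}

\begin{lemma}\label{lem:count}
Let $t>0$.
\begin{enumerate}
\item There are $O(X^{2n+2}t^{1-n})$ pairs with $H\geq t$.
\item If some $d_i$ equals $1$, then there are $O(X^{2n+2}t^{1-n}A^{-\beta})$ exceptional pairs with $K\geq t$, where $\beta=(n-1-2\kappa)/2>0$.
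\end{enumerate}
\end{lemma}

\begin{proof}
A lattice $L$ of rank $e$ with $\lmax(L)\ll X$ has $O(X^e/\det L)$ vectors of length $O(X)$. By \ref{L4} and dyadic summation, the number of pairs lying in a primitive such $L\subset\Z^{n+1}$ with $\det L\leq\Delta$ is
\begin{equation}\label{eq:schmidt}
O(X^{2e}\Delta^{n-1}).
\end{equation}
Part (i) follows on taking $L$ to be the saturation of $\Z x+\Z x'$ and $\Delta=X^2/t$.

For (ii), let $L$ be the lattice of common zeros of $\Lambda'$. It contains $x$ and $x'$, has rank $j+2$, and has determinant $X^2/(A_0^jK)$. We claim that $\lmax(L)\ll X$. By \ref{L2}, a non-zero vector of $L^*$ is the projection $\bar\ell$ of an integral linear form $\ell\notin\Lambda'$. If $\ell\notin\Lambda_1(x,x')$, then $\ell(x)$ or $\ell(x')$ is a non-zero integer, so $|\bar\ell|\gg1/X$. Otherwise
$$
|\bar\ell|=\frac{\det(\Lambda'+\Z\ell)}{\det\Lambda'}\gg\lambda_{n-j}(\Lambda_1(x,x'))>1.
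$$
The claim follows from \ref{L1}. Now \eqref{eq:schmidt} bounds the number of pairs with given $j$ by
$$
O\bigl(X^{2n+2}t^{1-n}(X^2/A_0^{n-1})^j\bigr),
$$
and $X^2/A_0^{n-1}\leq A^{-\beta}$ because $\eta$ is small.
\end{proof}

\section{Powers in progressions}

In this section we prove two upper bounds for the number of $m$-th powers in a structured set. The first is elementary and well known.

\begin{lemma}\label{lem:congruence}
Let $a\neq0$, $b$ and $g\geq1$ be integers. The solutions of $au^m\equiv b\bmod g$ lie in at most $2m^{\omega(g)}$ classes modulo some divisor $h$ of $g$ with $h\geq(g/\gcd(a,g))^{1/m}$.
\end{lemma}

\begin{proof}
We may divide by $\gcd(a,g)$ and then take $a=1$ and $g=p^e$. If $p^e\mid b$, the solutions form one class modulo $p^{\lceil e/m\rceil}$. Otherwise a solution exists only if $v_p(b)=jm<e$ for some $j$. Then $u=p^ju_0$, where $u_0$ lies in at most $m$ classes modulo $p^{e-jm}$, or at most $2m$ if $p=2$. These determine $u$ modulo $p^{e-j(m-1)}$, and $e-j(m-1)\geq e/m$.
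\end{proof}

The second bound says that a progression $Y$ of bounded rank contains at most about $|Y|^{1/m}$ powers of products of small primes. The exponent is best possible, as an interval shows. We write $\mathbb B$ for the closed unit ball.

\begin{lemma}\label{lem:tree}
Let $m\geq2$, $e\geq1$ and $j\geq0$ be integers, and let $C\geq1$ and $R\geq2$. Let $\Gamma$ be a lattice in $\R^e$, and let $\phi$ be a linear form of norm at most $R^C$ with $\phi(\Gamma)\subset\Z$. Put $Y=\phi(\Gamma\cap\mathbb B)$ and let $b\in\Z$. Consider the $y\in b+Y$ with $|y|\leq CR^{m(j+1)}$ that are divisible by $(p_1\cdots p_j)^m$ for some primes $p_1,\dots,p_j\in(R,2R]$. Their number is
$$
O_{m,e,j,C}\bigl(R^{me}|Y|^{1/m}\bigr).
$$
\end{lemma}

\begin{proof}
A maximal subset of $\Gamma\cap t\mathbb B$ with mutual distances greater than $1$ has at most $(2t+1)^e$ elements. Hence
\begin{equation}\label{eq:doubling}
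|\phi(\Gamma\cap t\mathbb B)|\leq(2t+1)^e|Y|.
\end{equation}
We argue by induction on $j$. For $j=0$ the bound on $|y|$ suffices, so let $j\geq1$.

Suppose first that $\phi$ vanishes on every vector of $\Gamma$ of length at most $(2R)^{-m}$. Covering $\mathbb B$ by $O(R^{me})$ sets of that diameter shows that $|Y|\ll R^{me}$, and we are done.

Otherwise choose $v\in\Gamma$ with $|v|\leq(2R)^{-m}$ and $\phi(v)\neq0$. For a prime $p\in(R,2R]$ put
$$
\Gamma_p=\{z\in\Gamma:p^m\mid\phi(z)\},\qquad Y_p=p^{-m}\phi(\Gamma_p\cap2\mathbb B).
$$
The quotients $y/p^m$, for $y\in b+Y$ divisible by $p^m$, lie in an integer translate of $Y_p$. The set $Y_p$ has the shape considered in the lemma, with lattice $\frac12\Gamma_p$ and linear form $2p^{-m}\phi$. By induction, the number we seek is
\begin{equation}\label{eq:step}
\ll R^{me}\sum_{R<p\leq2R}|Y_p|^{1/m}.
\end{equation}
At most $C$ of these primes divide $\phi(v)$, and for them \eqref{eq:doubling} gives $|Y_p|\leq5^e|Y|$. For any other $p$, the sets $l\phi(v)+p^mY_p$ with $0\leq l<p^m$ lie in distinct classes modulo $p^m$. They are all contained in $\phi(\Gamma\cap3\mathbb B)$, so $|Y_p|\leq7^e|Y|/R^m$. The sum in \eqref{eq:step} is therefore $O(|Y|^{1/m})$.
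\end{proof}

\section{The second moment}

In this section we show that a local solution of the system $F_i(x)=a_iu_i^{m_i}$ gives global solutions for most nearby tuples $\bF$.

\subsection{Local solutions}
Let $w\geq2$, and let $T$ be a finite set of places containing $\infty$ and all primes up to $w$. Put
$$
V_T=V(\R)\times\prod_{p\in T}V(\Z_p).
$$
A \emph{box} in $V_T$ is the product of a bounded rectangle of positive volume in $V(\R)$ with a residue class modulo an integer $W$ composed of primes in $T$. For $\calG\subset V_T$, let $\calG(A)$ be the set of $\bF\in V(\Z)$ with $(\bF/A,\bF)\in\calG$.

\begin{mydef}\label{def:local}
A \emph{local solution} at $\bG=(G_{i,v})\in V_T$ consists of non-zero integers $a_1,\dots,a_r$, a vector $\xi_\infty\in(-1,1)^{n+1}$ and primitive vectors $\xi_p\in\Z_p^{n+1}$ for $p\in T$, with the following properties.
\begin{enumerate}
\item $G_{i,\infty}(\xi_\infty)/a_i>0$ for all $i$.
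\item $G_{i,p}(\xi_p)/a_i$ is the $m_i$-th power of a non-zero element of $\Z_p$, for all $i$ and all $p\in T$.
\item Each $a_i$ has at most one prime factor outside $T$, and no prime outside $T$ divides two of the $a_i$.
\end{enumerate}
\end{mydef}

\begin{proposition}\label{prop:key}
There are constants $C,\delta>0$, depending only on $n$ and $\tau$, with the following property. Take a local solution at $\bG\in V_T$ and a neighbourhood $\calN$ of $\xi=(\xi_v)_{v\in T}$. Then $\bG$ has a neighbourhood $\calM$ such that the following holds for every box $\calB\subset\calM$ and every $\varepsilon>0$.

For all but a proportion $Cw^{-\delta}+o(1)$ of the $\bF\in\calB(A)$, there are at least $X^\iota A^{-\sigma-\varepsilon}$ pairwise non-proportional primitive vectors $x$ such that $(x/X,x)\in\calN$ and each $F_i(x)/a_i$ is the $m_i$-th power of a positive integer.
\end{proposition}

\subsection{The counting function}
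Choose a small closed cube $C_0$ centred at $\xi_\infty$, and an integer $W_0$ which is a product of large powers of all the primes in $T$. We arrange that $C_0$ contains no pair of vectors at an obtuse angle, and that $(x/X,x)\in\calN$ whenever $x/X\in C_0$ and $x\equiv\xi\bmod W_0$. Choose $\calM$ so small that its elements are congruent to $\bG$ modulo $W_0$. Shrinking $C_0$ and $\calM$, we may assume that for each real component $\bF$ of an element of $\calM$, the functions $F_i/a_i$ lie between two fixed positive constants on $C_0$.

Fix a box $\calB\subset\calM$. Its modulus $W$ is a multiple of $W_0$. Implied constants may now depend on all of these data. Let $\calX$ be the set of good vectors $x$ with $x/X\in C_0$ and $x\equiv\xi\bmod W$. By Lemma~\ref{lem:good}, we have $|\calX|\asymp X^{n+1}$. Distinct elements of $\calX$ are linearly independent.

We choose $\bF$ uniformly at random from $\calB(A)$, so that $F_1,\dots,F_r$ are independent. Fix an integer $k\geq2$ with $(AX^{d_i})^{n/k}\leq A^\eta$ for all $i$. When only one index $i$ is under discussion, we drop it from $F_i$, $a_i$, $d_i$ and $m_i$, and we put
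$$
B=AX^d,\qquad U=B^{1/m},\qquad R=U^{1/k}.
$$
For $x\in\calX$ we have $F(x)/a\asymp B$, and $F(x)$ lies in a class $b_0$ modulo $W$ that is independent of $F$ and $x$.

Since $W_0$ is highly divisible, Hensel's lemma and Definition~\ref{def:local}(ii) give a divisor $W'$ of $W$ and a class $u_0$ modulo $W'$ with the following property. For each $p\in T$, the map $u\mapsto au^m$ is a bijection
\begin{equation}\label{eq:hensel}
u_0+W'\Z_p\longrightarrow b_0+W\Z_p
\end{equation}
which multiplies all distances by $|W/W'|_p$.

Let $q=p_1\cdots p_{k-1}$ be a product of primes in $(R,2R]$. Define
$$
\psi_q(y)=\frac{W'}{W}\,q\,m|a|u^{m-1}
$$
if $y=au^m$ for a positive integer $u$ with $u\equiv u_0\bmod W'$ and $q\mid u$. Otherwise put $\psi_q(y)=0$. Let $\Psi=\Psi_i$ be the average of $\psi_q$ over all tuples $(p_1,\dots,p_{k-1})$. An integer $u\ll U$ has $O(1)$ prime factors greater than $R$. Hence, for $|y|\ll B$,
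\begin{equation}\label{eq:max}
\psi_q(y)\ll B/R,\qquad\Psi(y)\ll(\log A)^kB/U.
\end{equation}
Our counting function is
$$
\mathsf N(\bF)=\sum_{x\in\calX}\prod_{i=1}^r\Psi_i(F_i(x)).
$$

We call a bounded non-negative function on $\R$ \emph{unimodal} if its superlevel sets are intervals.

\begin{lemma}\label{lem:equi}
Fix a positive integer $g=hg'$, where $h$ is composed of primes in $T$ and $g'$ of primes outside $T$. Let $b\equiv b_0\bmod W$, and let $\varrho(b;g')$ be the number of solutions of $au^m\equiv b\bmod g'$. If $f$ is unimodal and supported on $0<y/a\ll B$, then
$$
\sum_{y\equiv b\bmod Wg}\Psi(y)f(y)=\frac{\varrho(b;g')}{Wg}\int_\R f+O_g\Bigl(\frac BR\sup f\Bigr).
$$
In particular, $\sum_{|y|\ll B}\Psi(y)\ll B$.
\end{lemma}

\begin{proof}
It suffices to treat $\psi_q$ in place of $\Psi$, with $f$ the indicator function of an interval. For large $A$, the integer $q$ is coprime to $Wg$. By \eqref{eq:hensel}, the relevant $u$ then form $\varrho(b;g')$ classes modulo $W'gq$. The summand is monotonic in $u$, so the result follows from comparison with an integral and \eqref{eq:max}.
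\end{proof}

\subsection{Correlations}
Let $f_x$ and $f_{x,x'}$ be the probability densities of $F(x)$ and $(F(x),F(x'))$ when $F$ is uniformly distributed on $A$ times its real rectangle. We define them at every point as normalised volumes of slices. Then $\int f_{x,x'}(y,t)\,dt=f_x(y)$ for all $y$. By the Brunn--Minkowski inequality, $f_x$ and $f_{x,x'}(y,\cdot)$ are unimodal. By Lemma~\ref{lem:pair}(ii), we have $f_x\ll1/B$ and $f_{x,x'}\ll1/(B^2\theta)$.

For $y\equiv b_0\bmod W$, the forms in our residue class with $F(x)=y$ make up a coset of $W\Lambda_d(x)$. So \ref{L3} and Lemma~\ref{lem:pair}(iii) give
$$
\Pr(F(x)=y)=Wf_x(y)+O(A^{-\eta}/B).
$$
By Lemma~\ref{lem:equi} we obtain $\E\,\Psi(F(x))=1+o(1)$, uniformly in $x$. Therefore
\begin{equation}\label{eq:first}
\E\,\mathsf N=(1+o(1))|\calX|.
\end{equation}

For distinct $x,x'\in\calX$, put
$$
E_i(x,x')=\E\,\Psi_i(F_i(x))\Psi_i(F_i(x')).
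$$
Suppose that $d\geq2$ or that the pair is not exceptional, so that $\lmax(\Lambda_d(x,x'))\ll A^{1-\eta}$. The vector $(F(x),F(x'))$ lies in a fixed coset of $W\Gamma_d$. For $(y,y')$ in this coset, \ref{L3} and Lemma~\ref{lem:pair}(ii) give
\begin{equation}\label{eq:joint}
\Pr\bigl(F(x)=y,\ F(x')=y'\bigr)=W^2g\,f_{x,x'}(y,y')+O(A^{-\eta}H/B^2)\ll H/B^2.
\end{equation}

We now bound $E_i$ in three ranges. Put $\varrho_i(g')=\max_b\varrho(b;g')$.

\begin{lemma}\label{lem:small}
Fix $H_0$. Uniformly over the non-exceptional pairs with $H\leq H_0$, we have $E_i(x,x')\leq\varrho_i(g')+o(1)$, where $g'$ is the part of $g$ prime to $T$.
\end{lemma}

\begin{proof}
Here $g$ and $1/\theta$ are bounded in terms of $H_0$. The error term in \eqref{eq:joint} therefore contributes $o(1)$. Given $y\equiv b_0\bmod W$, the coset of $W\Gamma_d$ confines $y'$ to one class modulo $Wg$, and this class reduces to $b_0$ modulo $W$. Lemma~\ref{lem:equi} gives
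$$
\sum_{y'}\Psi(y')\,W^2g\,f_{x,x'}(y,y')\leq W\varrho_i(g')f_x(y)+o(1/B).
$$
Multiply by $\Psi(y)$, sum over $y$ and apply Lemma~\ref{lem:equi} again.
\end{proof}

\begin{lemma}\label{lem:large}
If $d_i\geq2$ or the pair is not exceptional, then $E_i(x,x')\ll H^{1-1/m_i+\eta}$.
\end{lemma}

\begin{proof}
Write $x'=\rho x+O(X\theta)$ with $\rho\ll1$ real. Then $F(x')=\rho^dF(x)+O(B\theta)$. Given $y=F(x)$, the value $y'=F(x')$ thus lies in an interval of length $O(B\theta)$ and in one class modulo $g$. Let $\Sigma$ be the sum of $\Psi(y')$ over such $y'$ with $y'/a\asymp B$. By \eqref{eq:joint} and the last part of Lemma~\ref{lem:equi}, it suffices to show that
$$
\Sigma\ll BH^{-1/m+\eta}.
$$
If $y'=au^m$, then $u$ lies in an interval of length $O(U\theta)$. By Lemma~\ref{lem:congruence}, it also lies in $O(H^{\eta/2})$ classes modulo a divisor of $g$ of size $\gg g^{1/m}$. Note that $\theta g^{-1/m}\ll H^{-1/m}$.

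If $H\leq R^{1/2}$, then every $q$ is coprime to $g$ for large $A$. As $q\asymp U/R$, the first bound in \eqref{eq:max} gives
$$
\Sigma\ll\frac BR\,H^{\eta/2}\bigl(1+R\theta g^{-1/m}\bigr)\ll BH^{-1/m+\eta}.
$$
If $H>R^{1/2}$, then $(\log A)^k\ll H^{\eta/2}$, and the second bound in \eqref{eq:max} gives
$$
\Sigma\ll\frac BU\,H^{\eta}\bigl(1+U\theta g^{-1/m}\bigr).
$$
This is enough, because $1/U\ll H^{-1/m}$ by Lemma~\ref{lem:pair}(iv).
\end{proof}

\begin{lemma}\label{lem:exceptional}
If $d_i=1$ and the pair is exceptional, then $E_i(x,x')\ll A^{2\eta}K^{1-1/m_i}$.
\end{lemma}

\begin{proof}
Let $A'\asymp A$ be an upper bound for the distance between two possible forms $F$. Put
$$
Y=\{\ell(x'):\ell\in\Lambda_1(x),\ |\ell|\leq A'\},\qquad J=\#\{\ell\in\Lambda_1(x,x'):|\ell|\leq A'\}.
$$
Since $\lmax(\Lambda_1(x))\ll A$, we have
$$
|Y|\,J\leq\#\{\ell\in\Lambda_1(x):|\ell|\leq2A'\}\ll A^n/X=A^{n+1}/B.
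$$
Fix $y=F(x)$. The possible values $y'=F(x')$ lie in a translate of $Y$, and each arises from at most $J$ forms $F$. If $\Psi(y')\neq0$, then $y'$ is divisible by some $q^m$ and $|y'|\ll B=R^{mk}$.

Apply Lemma~\ref{lem:tree} to the lattice $\Lambda_1(x)/A'$ and the linear form $\ell\mapsto A'\ell(x')$, with $e=n$ and $j=k-1$. Since $R^{mn}\leq A^\eta$, there are $O(A^\eta|Y|^{1/m})$ such values $y'$. Using \eqref{eq:max} and summing over $y$, we obtain
$$
E_i(x,x')\ll A^{2\eta}\,\frac{J}{A^{n+1}}\,B^{2-1/m}\Bigl(\frac{A^{n+1}}{BJ}\Bigr)^{1/m}=A^{2\eta}\Bigl(\frac{JB^2}{A^{n+1}}\Bigr)^{1-1/m}.
$$
Finally, $JB^2/A^{n+1}=JX^2/A^{n-1}\ll K$ by \eqref{eq:K}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:key}}

\begin{proof}[Proof of Proposition \ref{prop:key}]
By \eqref{eq:max}, each term of $\mathsf N(\bF)$ is
\begin{equation}\label{eq:term}
\ll(\log A)^{rk}A^\sigma X^{\deg\tau}.
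\end{equation}
We expand $\E\,\mathsf N^2$ as a sum over pairs $(x,x')\in\calX^2$ and divide it into four parts. Fix a large $H_0$.

\emph{The diagonal.} By \eqref{eq:first} and \eqref{eq:term}, the pairs with $x=x'$ contribute
$$
\ll X^{2n+2}(\log A)^{rk}A^\sigma X^{-\iota}=o(|\calX|^2).
$$

\emph{Exceptional pairs.} Recall that $H\ll K$ and $H\leq X^2$. Lemmas~\ref{lem:large} and~\ref{lem:exceptional} give $\prod_iE_i\ll A^{c_1\eta}K^\sigma$, where $c_1$ depends only on $r$ and $\kappa$. We have $K\gg1$ and $\sigma<n-1$. Summing dyadically with Lemma~\ref{lem:count}(ii), these pairs contribute $O(X^{2n+2}A^{c_1\eta-\beta})=o(|\calX|^2)$.

\emph{Other pairs with $H>H_0$.} Lemma~\ref{lem:large} gives $\prod_iE_i\ll H^{\sigma+r\eta}$. By Lemma~\ref{lem:count}(i), these pairs contribute $O(|\calX|^2H_0^{\sigma+r\eta+1-n})$. The exponent is negative, and the implied constant is independent of $H_0$.

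\emph{Other pairs with $H\leq H_0$.} Fix $g'$ prime to $T$. The elements of $\calX$ are asymptotically equidistributed in $\PP^n(\Z/g'\Z)$, which has at least $g'^{\,n}$ points. So the proportion of pairs with $g'\mid g$ is at most $g'^{\,-n}+o(1)$. Only finitely many $g'$ occur. By Lemma~\ref{lem:small}, these pairs contribute at most $(\mathfrak S+o(1))|\calX|^2$, where
$$
\mathfrak S=\sum_{g'\text{ prime to }T}g'^{\,-n}\prod_{i=1}^r\varrho_i(g').
$$

Letting $A\to\infty$ and then $H_0\to\infty$, we conclude that
\begin{equation}\label{eq:second}
\E\,\mathsf N^2\leq(\mathfrak S+o(1))|\calX|^2.
\end{equation}

The term $g'=1$ of $\mathfrak S$ equals $1$. For the other terms, Lemma~\ref{lem:congruence} gives
$$
\varrho_i(g')\leq2m_i^{\omega(g')}g'^{\,1-1/m_i}\gcd(a_i,g')^{1/m_i}.
$$
We bound the resulting sum by an Euler product over $p\notin T$. A prime dividing no $a_i$ has Euler factor $1+O(p^{\sigma-n})$. By Definition~\ref{def:local}(iii) there are at most $r$ other primes, and each has Euler factor $1+O(p^{\sigma-n+1/2})$. All these primes exceed $w$, and $\sigma-n<-1$. Hence
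$$
\mathfrak S=1+O(w^{-\delta}),\qquad\delta=\min\{n-1-\sigma,\,1/2\},
$$
where the implied constant depends only on $n$ and $\tau$.

By \eqref{eq:first}, \eqref{eq:second} and Chebyshev's inequality, we have $\mathsf N(\bF)\geq|\calX|/2$ for all but a proportion $Cw^{-\delta}+o(1)$ of the $\bF\in\calB(A)$. For such $\bF$, \eqref{eq:term} shows that $\gg X^\iota A^{-\sigma}(\log A)^{-rk}$ terms of $\mathsf N(\bF)$ are non-zero. Each gives a vector $x$ of the required kind.
\end{proof}

\section{Approximation and thin sets}

In this section we deduce the results of the introduction from Proposition~\ref{prop:key}. We give $V_T$ the product $\mu$ of Lebesgue measure and the Haar probability measures.

\begin{lemma}\label{lem:cover}
Let $\calG\subset V_T$ be a bounded open set whose boundary has measure zero, and let $\mathcal E(A)\subset V(\Z)$ for each $A$. Suppose that every point of $\calG$ has a neighbourhood $\calM$ such that $|\mathcal E(A)\cap\calB(A)|\leq(\alpha+o(1))|\calB(A)|$ for all boxes $\calB\subset\calM$. Then
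$$
|\mathcal E(A)\cap\calG(A)|\leq(\alpha\mu(\calG)+o(1))A^M.
$$
\end{lemma}

\begin{proof}
For a box we have $|\calB(A)|\sim\mu(\calB)A^M$. As the boundary of $\calG$ is null, there are finite unions of boxes $\mathcal K\subset\calG\subset\mathcal K'$ such that the closure of $\mathcal K$ lies in $\calG$ and $\mu(\mathcal K'\setminus\mathcal K)$ is as small as we wish. By compactness, $\mathcal K$ can be partitioned into finitely many boxes, each contained in one of the neighbourhoods $\calM$. Summing over these boxes gives the result.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

We prove the following stronger statement.

\begin{theorem}\label{thm:general}
Let $\tau$ be admissible, let $\sigma/\iota<\kappa<\gamma$ and put $X=A^\kappa$. Fix $Q\geq1$ and $\varepsilon>0$. For all but $o(A^M)$ orbifolds of type $\tau$ with coefficients in $[-A,A]$, every adelic Campana point is approximated to level $Q$ by at least $X^\iota A^{-\sigma-\varepsilon}$ Campana points of height at most $X$ outside the boundary.
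\end{theorem}

\begin{proof}
Cover $\PP^n(\R)$ by finitely many open balls of diameter less than $1/Q$. It suffices to treat one \emph{target}, consisting of such a ball and a class in $\PP^n(\Z/Q\Z)$. Let $\mathcal E(A)$ be the set of orbifolds with coefficients in $(-A,A)$ which have an adelic Campana point in the target, but fewer than the stated number of Campana points in it. We must show that $|\mathcal E(A)|=o(A^M)$.

Take $w$ large, and let $T$ consist of $S$, the primes dividing $Q$ and the primes up to $w$. Let $\calG\subset V_T$ be the set of $\bG$ satisfying the following conditions. The real coefficients lie in $(-1,1)$, and no $G_{i,v}$ is the zero form. For each prime $p\in T\setminus S$ there is a primitive $\xi_p$ in the target such that each $v_p(G_{i,p}(\xi_p))$ is zero or at least $m_i$. The last condition depends only on $\bG$ modulo $p^{\max m_i}$. So $\calG$ is open with null boundary, and $\mathcal E(A)\subset\calG(A)$.

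Let $\bG\in\calG$. Choose vectors $\xi_v$ in the target for all $v\in T$, subject to the condition above when $v\notin S$, and with $\xi_\infty\in(-1,1)^{n+1}$. After a small perturbation, no $G_{i,v}(\xi_v)$ vanishes. Put
$$
a_i'=\operatorname{sign}\bigl(G_{i,\infty}(\xi_\infty)\bigr)\prod_{p\in T}p^{v_p(G_{i,p}(\xi_p))}.
$$
Then $G_{i,p}(\xi_p)/a_i'\in\Z_p^\times$ for each $p\in T$. By Dirichlet's theorem there are distinct primes $t_1,\dots,t_r\notin T$ such that $G_{i,p}(\xi_p)/(a_i't_i)$ is an $m_i$-th power in $\Z_p^\times$ for all $p\in T$. The integers $a_i=a_i't_i^{m_i+1}$ and the vectors $\xi_v$ form a local solution at $\bG$.

At every prime outside $S$, the valuation of $a_i$ is zero or at least $m_i$. The same is then true of $a_iu^{m_i}$ for any positive integer $u$. So, if $\calN$ is small, the vectors given by Proposition~\ref{prop:key} are Campana points in the target, of height at most $X$ and outside the boundary. Lemma~\ref{lem:cover} now gives
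$$
|\mathcal E(A)|\leq(2^MCw^{-\delta}+o(1))A^M.
$$
Since $w$ is arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The first assertion follows from Lemma~\ref{lem:ranges} and Theorem~\ref{thm:general}. It remains to see that a positive proportion of orbifolds have an adelic Campana point. If $p>\sum d_i$, then the non-zero form $F_1\cdots F_r\bmod p$ does not vanish on all of $\PP^n(\F_p)$, so there is a local Campana point at $p$. For the other primes it suffices that the coefficient of $x_0^{d_i}$ in each $F_i$ be a unit. This holds for a positive proportion of orbifolds.
\end{proof}

\subsection{Proof of Theorem \ref{thm:thin}}

\begin{proof}[Proof of Theorem \ref{thm:thin}]
(i) We may assume that $Z=Z_1\cup\dots\cup Z_s$, where each $Z_j$ either lies in a proper closed subset or is the image of the rational points of a geometrically irreducible finite cover of degree at least $2$.

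We use the Lang--Weil estimate and \cite[Thm.~3.6.2]{SER}. The latter says that, for infinitely many $p$, the $\F_p$-points of such a cover map onto a proportion of the $\F_p$-points of the base that is bounded away from $1$. So there are $\alpha>0$ and, for each $j$, infinitely many primes $p$ with the following property. At least a proportion $\alpha$ of the pairs $(\bar\bF,\bar P)\in V(\F_p)\times\PP^n(\F_p)$ satisfy $\prod_i\bar F_i(\bar P)\neq0$ and are not the reduction of any $(\bF,P)\in Z_j$ with $\bF$ integral. Call a class $\bar\bF$ \emph{free} if it occurs in such a pair. Then at least a proportion $\alpha$ of the classes are free.

Choose $l$ such primes for each $j$, all distinct, and let $Q$ be their product. All but a proportion $s(1-\alpha)^l+o(1)$ of the tuples $\bF$ have, for each $j$, a chosen prime $p_j$ at which they are free. Suppose that such an $\bF$ has an adelic Campana point. Replace its component at each $p_j$ by a lift of the corresponding $\bar P$, which is a local Campana point. Any Campana point $P$ approximating the result to level $Q$ satisfies $(\bF,P)\notin Z$. We conclude by applying Theorem~\ref{thm:main} and letting $l\to\infty$.

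(ii) Fix a prime $p>e+\sum d_i$. For any primitive form $G$ of degree at most $e$, there is a point of $\PP^n(\F_p)$ at which $GF_1\cdots F_r$ does not vanish. Its lifts are local Campana points. Hence approximation to level $p$ gives a Campana point at which $G$ does not vanish, and it does so for every such $G$.
\end{proof}

Corollary~\ref{cor:hyperplanes} follows, since $n+1+c$ hyperplanes have $\deg\tau=n+1+c-\sum1/m_i$.

\subsection{Proof of Theorem \ref{thm:diagonal}}

\begin{proof}[Proof of Theorem \ref{thm:diagonal}]
The type $\tau=(1,m;\dots;1,m)$ has $\deg\tau=r-r/m<n-1$, so it is admissible. Let $T$ consist of $\infty$ and the primes up to $w$. Let $\calG\subset V_T$ be the set of $\bG$, with real coefficients in $(-1,1)$, such that for every $v\in T$ the forms $\bG_v$ are in general position and $Y_{\bG_v}(\Q_v)\neq\emptyset$. The family $Y_\bG$ is smooth and proper over the locus of general position, so the last condition is open and closed on that locus. Thus $\calG$ is open with null boundary.

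Let $\bG\in\calG$. For each $v\in T$, choose a point $(u_{i,v})$ of $Y_{\bG_v}(\Q_v)$ with no zero coordinate, and a vector $\zeta_v$ with $G_{i,v}(\zeta_v)=u_{i,v}^m$ for all $i$. There is a positive integer $a$, composed of primes $p\in T$ and with $v_p(a)<m$, such that for each $p\in T$ the vector $\xi_p=as_p^m\zeta_p$ is primitive for some $s_p\in\Q_p^\times$. Then
$$
G_{i,p}(\xi_p)=a(s_pu_{i,p})^m.
$$
The left side is integral and $v_p(a)<m$, so $s_pu_{i,p}\in\Z_p$.

Let $\xi_\infty$ be a small positive multiple of $\zeta_\infty$, and let $a_i=\pm a$ have the sign of $u_{i,\infty}^m$. A minus sign occurs only if $m$ is odd, in which case $-1$ is an $m$-th power. We have therefore found a local solution at $\bG$.

Any vector $x$ given by Proposition~\ref{prop:key} satisfies $F_i(x)=a(\pm u_i)^m$ for some positive integers $u_i$, and so yields a point of $Y_\bF(\Q)$. By Lemma~\ref{lem:cover}, at most $(2^MCw^{-\delta}+o(1))A^M$ tuples with coefficients in $[-A,A]$ violate the Hasse principle. We let $w\to\infty$.
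\end{proof}

\end{document}
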